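\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ch}{\mathcal H}
\newcommand{\cl}{\mathcal L}
\newcommand{\cc}{\mathcal C}
\newcommand{\cd}{\mathcal D}
\newcommand{\cv}{\mathcal V}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\dpr}[2]{\langle #1,#2\rangle}

\title[Uniqueness for the NLS in anisotropic traps and boxes]
{Uniqueness of positive standing waves for the nonlinear Schr\"odinger equation in anisotropic traps and in boxes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Positive solutions of $-\Delta u+Vu+\om u=u^p$ are known to be unique in the whole space, in balls and in the isotropic harmonic trap. The proofs reduce the equation to an ODE. Without radial symmetry much less is known, even for the Gross--Pitaevskii equation in a trap with unequal frequencies, or for the Lane--Emden equation in a three dimensional cube.

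We settle both problems for every Sobolev subcritical power $p\geq 2$. The domain is any product of intervals, bounded or not, the potential is a sum of one dimensional traps, and the frequency is arbitrary. We show that there is exactly one positive solution, up to the symmetries of the problem, and that it is non-degenerate and has Morse index one. If in addition $p\leq 1+\frac4n$, the normalized ground states are unique. The main tool is a Sturm oscillation theorem in several variables, which we derive from correlation inequalities.
\end{abstract}

\maketitle

\section{Introduction}
The traps that hold Bose--Einstein condensates are seldom spherical. They may have three different frequencies, leave one direction unconfined, or have flat walls. The uniqueness theory for the corresponding standing waves, on the other hand, is mostly radial. In this article we develop such a theory for traps of product type.

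\subsection{The model}
Let $n\geq 2$. We consider
\begin{equation}\label{nls}
i\psi_t+\Delta\psi-V(x)\psi+|\psi|^{p-1}\psi=0,\qquad x\in\Om\subset\R^n,
\end{equation}
with Dirichlet boundary conditions, in the following geometry.

\begin{definition}\label{trap}
The pair $(\Om,V)$ is a separable trap if
\begin{itemize}
\item $\Om=\prod_{j=1}^n(-L_j,L_j)$ with $0<L_j\leq\infty$;
\item $V(x)=\sum_{j=1}^nV_j(x_j)$, where $V_j\in C^1(\R)$ is even and $V_j(0)=0$;
\item $sV_j'(s)$ is non-decreasing on $[0,\infty)$ and grows at most polynomially.
\end{itemize}
The direction $j$ is called free if $L_j=\infty$ and $V_j\equiv0$.
\end{definition}

The energy space is $X=\{f\in H^1_0(\Om):\int Vf^2<\infty\}$. Let $\ch=-\Delta+V$ be the self-adjoint operator with form domain $X$, and let $\si_0$ be the bottom of its spectrum. Standing waves $\psi=e^{i\om t}u$ with a positive profile solve
\begin{equation}\label{eq}
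-\Delta u+Vu+\om u=u^p,\qquad u>0,\qquad u\in X.
\end{equation}
We take $\om>-\si_0$. We write $p_n^*=\frac{n+2}{n-2}$ for $n\geq3$ and $p_2^*=\infty$.

\subsection{Earlier work}
In the radial case, uniqueness for \eqref{eq} is classical. It is due to Kwong \cite{Kw} for $V=0$. For $V=|x|^2$ we refer to Kabeya--Tanaka \cite{KT}, Hirose--Ohta \cite{HO} and Shioji--Watanabe \cite{SW}.

For the anisotropic harmonic trap $V=\sum\gamma_j^2x_j^2$, the uniqueness results that we know of are perturbative. Grossi \cite{G2} treats single peak solutions in the semiclassical regime. Guo, Lin and Wei \cite{GLW} prove that the planar Gross--Pitaevskii minimizers of \cite{GS} are unique when the mass is close to the critical one. For the partial confinement $V=x_1^2+x_2^2$ in $\R^3$, Bellazzini, Boussa\"id, Jeanjean and Visciglia \cite{BBJV} construct positive waves and prove their stability as a set.

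For $V=0$ and $\om=0$, \eqref{eq} is the Lane--Emden problem. A well-known conjecture, going back to \cite{GNN,Ka,Da}, asserts uniqueness in every bounded convex domain for $1<p<p_n^*$. In the plane, Dancer \cite{Da} proved it for domains with two axes of symmetry (see also \cite{DGP}), and Lin \cite{Li} proved it for least energy solutions. These proofs use the topology of nodal curves. For $n\geq3$, the results known to us require that the domain be close to a ball \cite{Zo}, that $p$ be close to $1$ \cite{DGP}, or that the domain be symmetric and $p$ close to $p_n^*$ \cite{G1}. They do not cover the cube with $p=3$. For $\om\neq0$ the problem is difficult already in a square, where McKenna, Pacella, Plum and Roth \cite{MPPR} gave a computer-assisted proof for $p=2$ and $-\si_0<\om\leq0$.

Our starting point is the non-degeneracy proof of Stanislavova and Stefanov \cite{SS} for radial traps, which builds on \cite{CGNT,FLS}. It has two parts. On non-radial functions, the linearized operator is controlled by differentiating the equation and using the monotonicity of the trap. On radial functions, a kernel element would be a second eigenfunction, orthogonal to both $u$ and $u^p$, and this contradicts Sturm's oscillation theorem. A notable feature of \cite{SS} is that orthogonality to $u$ is obtained without any scaling symmetry. For recent radial results in the same circle of ideas, see \cite{Lv,SZ}.

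\subsection{Main results}
\begin{theorem}\label{main}
Let $(\Om,V)$ be a separable trap, $2\leq p<p_n^*$ and $\om>-\si_0$. Then \eqref{eq} has exactly one solution, up to translations in the free directions. After such a translation, the solution $u_\om$ is even in each variable and $\p_ju_\om<0$ for $x_j>0$. The map $\om\mapsto u_\om\in X$ is $C^1$. The operator
$$
\cl_+=-\Delta+V+\om-pu_\om^{p-1}
$$
has exactly one negative eigenvalue, which is simple, and
$$
\operatorname{Ker}[\cl_+]=\operatorname{span}\{\p_ju_\om:\ j\text{ is a free direction}\}.
$$
\end{theorem}
{\bf Note:} The theorem concerns all positive solutions in $X$. No assumption is made on their energy or Morse index.

We record two special cases.
\begin{corollary}
\begin{enumerate}
\item Let $n\in\{2,3\}$, $\gamma_j\geq0$ and $\om>-\sum\gamma_j$. The Gross--Pitaevskii equation $-\Delta u+\sum\gamma_j^2x_j^2u+\om u=u^3$ in $\R^n$ has exactly one positive solution in $X$, up to translations in the directions with $\gamma_j=0$.
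\item Let $\Om\subset\R^n$ be a bounded rectangular box, with first Dirichlet eigenvalue $\lambda_1$. For $2\leq p<p_n^*$ and $\lambda<\lambda_1$, the equation $-\Delta u=\lambda u+u^p$ has exactly one positive solution in $H^1_0(\Om)$.
\end{enumerate}
\end{corollary}

Our second result concerns normalized ground states. These are the minimizers of
$$
E[f]=\frac12\int_\Om(|\nabla f|^2+V|f|^2)-\frac1{p+1}\int_\Om|f|^{p+1}
$$
among complex valued $f\in X$ of prescribed mass $\|f\|^2=M>0$.

\begin{theorem}\label{mass}
Let $(\Om,V)$ be a separable trap other than $(\R^n,0)$, and let $2\leq p\leq1+\frac4n$. Then
$$
\frac{d}{d\om}\|u_\om\|^2>0\qquad\text{for all }\om>-\si_0 .
$$
For each $M>0$ there is at most one normalized ground state of mass $M$, up to a constant phase and translations in the free directions.
\end{theorem}

{\bf Remarks:}
\begin{itemize}
\item For $n=2$ and $p=3$, Theorem \ref{mass} gives the uniqueness of the minimizers of \cite{GS} in every harmonic trap and for every subcritical mass. Theorems \ref{main} and \ref{mass} also supply the spectral and slope conditions of the stability theory of \cite{GSS}.
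\item The hypothesis $p\geq2$, which forces $n\leq5$, enters through the convexity of $s\mapsto s^{p-1}$. We do not treat $1<p<2$, nor general convex domains.
\item Two steps are added to the scheme of \cite{SS}. First, Sturm's theorem is replaced by the statement that a second even eigenfunction, divided by the first, is monotone in each variable. Second, we apply the two orthogonality relations to the difference of two waves of different frequencies. This is what lets us reach solutions of unknown Morse index.
\end{itemize}

Section \ref{sec2} collects the spectral facts and correlation inequalities that we need. In Section \ref{sec3} we construct ground states and show that every positive solution is supermodular. Section \ref{sec4} contains the oscillation theorem and the proofs of the main results. Standard regularity and symmetry arguments are placed in the Appendix.

\section{Preliminaries}\label{sec2}
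From now on $(\Om,V)$ is a separable trap, $2\leq p<p_n^*$ and
$$
q=p-1\geq1 .
$$
The condition $p<p_n^*$ is equivalent to $nq<2(p+1)$.

\subsection{Function spaces and monotonicity}
We denote the norm and inner product of $L^2(\Om)$ by $\|\cdot\|$ and $\dpr{\cdot}{\cdot}$. For $\om>-\si_0$, the form of $\ch+\om$ defines an equivalent norm on $X$, and $X\hookrightarrow L^{p+1}$.

A function is \emph{even} if it is even in each variable. We identify such a function with its restriction to $\Om_+=\prod(0,L_j)$. It is \emph{increasing} if it is non-decreasing in each variable on $\Om_+$, and \emph{decreasing} if its negative is increasing. It is \emph{strictly decreasing} if it is $C^1$ and all of its partial derivatives are negative in $\Om_+$.

Let $x\wedge y$ and $x\vee y$ be the coordinatewise minimum and maximum. A function $W$ is \emph{supermodular} if
$$
W(x)+W(y)\leq W(x\wedge y)+W(x\vee y),\qquad x,y\in\Om_+ .
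$$
For $W\in C^2(\Om_+)$, this holds if $\p_i\p_jW\geq0$ for all $i\neq j$.

\subsection{Some spectral theory}\label{spec}
We shall meet operators of the form
\begin{equation}\label{A}
A=\ch+\om-W,\qquad \om>-\si_0,
\end{equation}
where $W$ is even, bounded, continuous and tends to zero at infinity. We let $A$ act on even functions, and denote its first two min-max values by $\mu_0(A)\leq\mu_1(A)$. The following facts are standard.
\begin{itemize}
\item The essential spectrum lies in $[\om+\si_0,\infty)$. Thus $\mu_k(A)$ is an isolated eigenvalue whenever $\mu_k(A)\leq0$.
\item If $\mu_0(A)\leq0$, it is a simple eigenvalue, with a positive normalized eigenfunction $\Psi_0\in C^1(\Om)$.
\item We have $\int|W|f^2\leq C\|W\|_{L^{(p+1)/q}}\|f\|_X^2$. Hence $\mu_0$ and $\mu_1$ depend continuously on $(\om,W)\in\R\times L^{(p+1)/q}$. So does $\Psi_0\in L^2$, as long as $\mu_0<0$.
\end{itemize}
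A solution $u$ of \eqref{eq} gives rise to the linearized operators
$$
\cl_+=\ch+\om-pu^q,\qquad \cl_-=\ch+\om-u^q .
$$
They satisfy $\cl_+u=-qu^p$ and $\cl_-u=0$. For even $u$ it follows that $\mu_0(\cl_+)<0$. Since $u>0$, it also follows that $\mu_0(\cl_-)=0<\mu_1(\cl_-)$, with first eigenfunction $u/\|u\|$.

\subsection{Correlation inequalities}
For non-negative functions on $(0,\infty)^n$, we write $f\preceq g$ if
$$
f(x)g(y)\leq f(x\wedge y)\,g(x\vee y)\qquad\text{for all }x,y .
$$
Functions on $\Om_+$ are extended by zero. These properties are immediate.
\begin{itemize}
\item The relation is preserved under products and positive powers.
\item If $f\preceq g$ and $f>0$ on $\Om_+$, then $g/f$ is increasing.
\item If $f\preceq f$ and $k\geq0$, then $f\preceq fk$ for increasing $k$, and $fk\preceq f$ for decreasing $k$.
\end{itemize}
We use the four functions theorem of Ahlswede and Daykin, in the form of \cite[Theorem 2.1]{KR}. It states that non-negative measurable functions on $(0,\infty)^n$ with $f_1(x)f_2(y)\leq f_3(x\wedge y)f_4(x\vee y)$ for all $x,y$ satisfy
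\begin{equation}\label{four}
\int f_1\int f_2\leq\int f_3\int f_4 .
\end{equation}
The first part of the next lemma is the FKG inequality \cite{FKG}.

\begin{lemma}\label{fkg}
Let $m$ be positive and integrable on $\Om_+$, with $m\preceq m$. Let $h\in L^1(m\,dx)$ be increasing.
\begin{enumerate}
\item If $g$ is increasing and $g,gh\in L^1(m\,dx)$, then $\int m\int mgh\geq\int mg\int mh$.
\item If $k$ is bounded and strictly decreasing, and $h$ is not a.e. constant, then
$$
\int m\int mkh<\int mk\int mh .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), truncate and add constants, so that $g,h$ are bounded and non-negative. Then apply \eqref{four} to $mg,mh,m,mgh$.

In (2), the weak inequality follows from (1). Suppose that equality holds, and let $\chi\in C^1_c(\Om_+)$. For small $\epsilon>0$ both $k\pm\epsilon\chi$ are decreasing. Applying (1) to them gives $\int m\int m\chi h=\int m\chi\int mh$. Since $\chi$ is arbitrary, $h$ is constant.
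\end{proof}

Transferring correlation inequalities to Schr\"odinger operators through the Trotter formula is a known technique, see \cite{Si,Mi}. We need the following version.

\begin{lemma}\label{heat}
Let $A,\tilde A$ be of the form \eqref{A}, with potentials satisfying $e^W\preceq e^{\tilde W}$. If $f,g\in L^2$ are even and $f\preceq g$, then $e^{-tA}f\preceq e^{-t\tilde A}g$ for all $t>0$.
\end{lemma}
\begin{proof}
On even functions, the free heat flow $e^{t\Delta}$ of $\R^n$ has the kernel
$$
K(x,y)=\prod_{j=1}^n(\pi t)^{-1/2}e^{-(x_j^2+y_j^2)/4t}\cosh\frac{x_jy_j}{2t},\qquad x,y\in(0,\infty)^n .
$$
Since $\p_a\p_b\log\cosh(ab)\geq0$ for $a,b>0$, we have
$$
K(x,y)K(x',y')\leq K(x\wedge x',y\wedge y')K(x\vee x',y\vee y').
$$
Apply \eqref{four} to $K(x,\cdot)f$, $K(x',\cdot)g$, $K(x\wedge x',\cdot)f$ and $K(x\vee x',\cdot)g$. This gives $e^{t\Delta}f\preceq e^{t\Delta}g$.

The function $1_\Om e^{-tV}$ is a product of functions of one variable. Therefore
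$$
1_\Om e^{t(W-V)}\preceq1_\Om e^{t(\tilde W-V)} .
$$
By Kato's form of the Trotter formula \cite{Kato}, $(1_\Om e^{t(W-V-\om)/N}e^{t\Delta/N})^Nf\to e^{-tA}f$ in $L^2$, and likewise for $\tilde A$. The approximants satisfy the required inequality. The limits then satisfy it for a.e. $(x,y)$, and so everywhere, because they are continuous in $\Om$.
\end{proof}

\section{Existence and shape of the waves}\label{sec3}
We begin with the standard properties of solutions. Let $\cd$ be the space of even functions $\xi\in X\cap H^2(\Om)\cap C^1(\overline\Om)$ such that $\xi$ and $\nabla\xi$ decay exponentially.

\begin{proposition}\label{apost}
Let $u$ solve \eqref{eq} with $\om>-\si_0$. Then $u\in C^2(\overline\Om)$, and $e^{\delta|x|}\p^\alpha u$ lies in $L^\infty$ for $|\alpha|\leq2$ and in $L^2$ for $|\alpha|\leq3$, for some $\delta>0$. After a translation in the free directions, $u$ is even and $\p_ju<0$ for $x_j>0$. For such $u$, any even $\xi\in X$ with $\cl_+\xi\in\operatorname{span}[u]$ belongs to $\cd$.
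\end{proposition}

The proof is in the Appendix. An even solution of \eqref{eq} with $\om>-\si_0$ will be called a \emph{wave}. By Proposition \ref{apost}, every solution is a translate of a wave, and every wave is strictly decreasing.

\subsection{Variational construction}
\begin{lemma}\label{compact}
A bounded subset of $X$ consisting of non-negative, even, decreasing functions is precompact in $L^{p+1}$.
\end{lemma}
\begin{proof}
Extend the functions by zero. Let $Q$ range over the unit lattice cubes outside $(-N,N)^n$. By monotonicity, $\int_Qf^2\leq\|f\|^2/N$. Interpolating with the $H^1(Q)$ bound, we see that $\sup_Q\|f\|_{L^{p+1}(Q)}\to0$ as $N\to\infty$, uniformly in $f$. Also
$$
\sum_Q\int_Qf^{p+1}\leq C\sup_Q\|f\|^q_{L^{p+1}(Q)}\|f\|^2_{H^1}.
$$
So the tails are uniformly small, and Rellich's theorem applies.
\end{proof}

\begin{proposition}\label{exist}
For each $\om>-\si_0$ there is a wave $v_\om$ with $\mu_1(\cl_+)\geq0$. Moreover, $\|v_\om\|_{L^{p+1}}\to0$ as $\om\downarrow-\si_0$.
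\end{proposition}
\begin{proof}
Let $J(\om)>0$ be the infimum of $\dpr{(\ch+\om)f}{f}$ over $\|f\|_{L^{p+1}}=1$. Steiner symmetrization in $x_1,\dots,x_n$ does not increase this form. By Lemma \ref{compact}, there is a non-negative even minimizer $f$, and $v_\om=J(\om)^{1/q}f$ is a wave. The second variation gives $\cl_+\geq0$ on $\{v_\om^p\}^\perp$. Hence $\mu_1(\cl_+)\geq0$.

In each direction that is not free, the operator $-\p_j^2+V_j$ has compact resolvent. Let $\varphi$ be the product of the ground states of these operators. Let $z\in\R^d$ be the free variables. Testing with $\varphi\,e^{-\epsilon^2|z|^2}$, where $\epsilon^2=\om+\si_0$, we obtain
$$
\|v_\om\|^q_{L^{p+1}}=J(\om)\leq C\epsilon^{2-\frac{dq}{p+1}}\to0 .\qedhere
$$
\end{proof}

\subsection{The operator $\cl_+$ on odd functions}
Fix a wave $u$, and put $\cv=V+\om-pu^q$ and $\Om_i=\{x\in\Om:x_i>0\}$. Let $Y_i$ consist of the functions in $H^1(\Om_i)\cap L^2(V\,dx)$ that vanish on $\p\Om_i$, except possibly on the face $x_i=L_i$.

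Across each face of $\Om$, we reflect $u$ oddly and $V$ evenly. The extension solves $-\Delta u+(V+\om)u=|u|^qu$ in $\R^n$, with $V$ locally Lipschitz. The function $y=-\p_iu$ is even across the face $x_i=L_i$. Thus $y\in Y_i$ satisfies a Neumann condition there, and
\begin{equation}\label{y}
(-\Delta+\cv)y=V_i'u\geq0,\qquad y>0\quad\text{in }\Om_i .
\end{equation}
The next lemma plays the role of the argument for the first spherical harmonic in \cite{SS}.

\begin{lemma}\label{odd}
For all $\zeta\in Y_i$,
\begin{equation}\label{form}
\int_{\Om_i}|\nabla\zeta|^2+\cv\zeta^2\geq0 .
\end{equation}
In particular, $\cl_+\geq0$ on functions that are odd in $x_i$. On these functions, its kernel is spanned by $\p_iu$ if the direction $i$ is free, and is trivial otherwise.
\end{lemma}
\begin{proof}
By density we may take $\zeta$ bounded, with bounded support. Test \eqref{y} with $\zeta^2/(y+\delta)$, use the inequality $\nabla y\cdot\nabla\frac{\zeta^2}{y+\delta}\leq|\nabla\zeta|^2$, and let $\delta\downarrow0$. This gives \eqref{form}.

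Let $f\neq0$ be odd in $x_i$, with $\cl_+f=0$. Then $|f|$ gives equality in \eqref{form}. So $|f|$ solves $(-\Delta+\cv)|f|=0$ in $\Om_i$, with a Neumann condition on $x_i=L_i$, and it is positive in $\Om_i$. As this applies to every such $f$, the kernel is at most one dimensional. Since $f$ also vanishes on $x_i=L_i$, Hopf's lemma forces $L_i=\infty$. Testing \eqref{y} with $|f|$ gives $\int V_i'u|f|=0$, so $V_i\equiv0$. Conversely, if $i$ is free, then $\cl_+\p_iu=0$.
\end{proof}

\subsection{Supermodularity}
\begin{proposition}\label{super}
Every wave satisfies $\p_i\p_ju\geq0$ in $\Om_+$ for $i\neq j$. Consequently, if $a,b$ are waves, of possibly different frequencies, and $0\leq s\leq1$, then $(sa+(1-s)b)^q$ is supermodular.
\end{proposition}
\begin{proof}
Let $D=\{x\in\Om:x_i>0,\ x_j>0\}$ and $w=\p_i\p_ju$. Since $\p_i\p_jV=0$, two differentiations of the equation give
\begin{equation}\label{w}
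(-\Delta+\cv)w=pq\,u^{q-1}\p_iu\,\p_ju-V_i'\p_ju-V_j'\p_iu>0\quad\text{in }D .
\end{equation}
The corresponding equation for the reflected solution has a locally bounded right-hand side, because $q\geq1$. So $w$ is $C^1$ across the faces. By parity, it satisfies a Neumann condition on $x_i=L_i$ and $x_j=L_j$, and it vanishes on the rest of $\p D$.

Suppose that $z=\max(-w,0)$ is not identically zero. Testing \eqref{w} with $z$ gives
\begin{equation}\label{neg}
\int_D|\nabla z|^2+\cv z^2<0 .
\end{equation}
If $L_j=\infty$, the even extension of $z$ in $x_j$ belongs to $Y_i$ and contradicts \eqref{form}.

If $L_j<\infty$, define $\hat z$ on $\Om_i$ by replacing the argument $x_j$ of $z$ with $L_j-|x_j|$. Then $\hat z\in Y_i$, since $z$ vanishes on $x_j=0$. Let $\zeta\in Y_i$ be the Steiner symmetrization of $\hat z$ in $x_j$. The P\'olya--Szeg\H{o} inequality gives $\int_{\Om_i}|\nabla\zeta|^2\leq2\int_D|\nabla z|^2$. Now $\zeta$ is also the Steiner symmetrization of the even extension of $z$, and $\cv$ is non-decreasing in $|x_j|$. Hence $\int_{\Om_i}\cv\zeta^2\leq2\int_D\cv z^2$. Again \eqref{neg} contradicts \eqref{form}. Thus $w\geq0$.

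Finally, for $c=sa+(1-s)b$ we have in $\Om_+$
$$
\p_i\p_jc^q=qc^{q-1}\p_i\p_jc+q(q-1)c^{q-2}\p_ic\,\p_jc\geq0 .\qedhere
$$
\end{proof}

\section{Non-degeneracy and uniqueness of the waves}\label{sec4}

\subsection{A Sturm oscillation theorem in several variables}
In one variable, Sturm's theory shows that the quotient of the second even eigenfunction by the first is monotone. We prove that this persists for supermodular potentials. The proof of (2) adapts a known argument for monotone Markov chains, such as the Glauber dynamics of a ferromagnet \cite{Na}.

\begin{proposition}\label{sturm}
Let $A$ be of the form \eqref{A}, with $W$ supermodular and $\mu_0(A)\leq0$. Put
$$
\cc_A=\{\Psi_0h\in L^2:\ h\text{ is increasing}\}.
$$
\begin{enumerate}
\item $\Psi_0\preceq\Psi_0$. If $\tilde A$ is another such operator and $W-\tilde W$ is decreasing, then its first eigenfunction $\tilde\Psi_0$ belongs to $\cc_A$.
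\item If $\mu_1(A)=0$, then $\operatorname{Ker}[A]$ contains a function $\Psi_1=\Psi_0h$ with $h$ increasing and not a.e. constant.
\item If $\mu_1(A)>0$ and $\xi$ is an even function in the domain of $A$ with $A\xi\in\cc_A$, then $\xi\in\cc_A$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The hypotheses give $e^W\preceq e^{\tilde W}$. The function $f=1_\Om e^{-|x|^2}$ satisfies $f\preceq f$. By Lemma \ref{heat}, $e^{-tA}f\preceq e^{-t\tilde A}f$. After multiplication by positive constants, the two sides converge in $L^2$ to $\Psi_0$ and $\tilde\Psi_0$ as $t\to\infty$. So $\Psi_0\preceq\tilde\Psi_0$, and $\tilde\Psi_0/\Psi_0$ is increasing. The choice $\tilde A=A$ gives $\Psi_0\preceq\Psi_0$.

For the other parts, observe that $\cc_A$ is a closed convex cone containing $\pm\Psi_0$. Its span is dense in the even functions, since the indicators of the sets $\{x:x_j>y_j\text{ for all }j\}$ are increasing. We claim that
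\begin{equation}\label{inv}
e^{-tA}\cc_A\subset\cc_A .
\end{equation}
By truncating $h$ and adding a constant, it suffices to consider $\Psi_0h$ with $h$ bounded and non-negative. Then $\Psi_0\preceq\Psi_0h$. Lemma \ref{heat} gives $e^{-t\mu_0}\Psi_0\preceq e^{-tA}(\Psi_0h)$, which proves \eqref{inv}. Note also that if $f\in\cc_A$, then $f^\perp=f-\dpr{f}{\Psi_0}\Psi_0\in\cc_A$.

(2) Choose $f\in\cc_A$ that is not orthogonal to $\operatorname{Ker}[A]$. As $t\to\infty$, $e^{-tA}f^\perp$ converges to the projection $\Psi_1\neq0$ of $f$ onto $\operatorname{Ker}[A]$. By \eqref{inv}, $\Psi_1\in\cc_A$. Since $\Psi_1\perp\Psi_0$, the quotient is not constant.

(3) With $f=A\xi$, we have $\xi=c\Psi_0+\int_0^\infty e^{-tA}f^\perp\,dt$ for some $c\in\R$. This lies in $\cc_A$ by \eqref{inv}.
\end{proof}

By Proposition \ref{super}, this result applies to $\cl_+$ and $\cl_-$ for every wave $u$. Applying (1) to $\cl_-$, and then to the pair $\cl_+,\cl_-$, we find
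\begin{equation}\label{ulog}
u\preceq u,\qquad u\in\cc_{\cl_+}.
\end{equation}

\subsection{Non-degeneracy of waves of Morse index one}
Fix a wave $u$. Put
$$
R=x\cdot\nabla u+\frac2qu,\qquad U=2V+x\cdot\nabla V .
$$
By Definition \ref{trap}, $U$ is increasing. A direct computation gives $\cl_+R=-(2\om+U)u$ in $\Om$, while $R=(x\cdot\nu)\p_\nu u$ on $\p\Om$. By Green's formula, for $\xi\in\cd$,
\begin{equation}\label{ell}
\ell(\xi):=\int_\Om(2\om+U)u\xi+\int_{\p\Om}(x\cdot\nu)\,\p_\nu u\,\p_\nu\xi=-\dpr{R}{\cl_+\xi}.
\end{equation}
In particular, since $p<p_n^*$,
\begin{equation}\label{poh}
\ell(u)=q\dpr{R}{u^p}=\Big(2-\frac{nq}{p+1}\Big)\int_\Om u^{p+1}>0 .
\end{equation}

\begin{lemma}\label{dual}
Let $\xi\in\cd$. Suppose that $\dpr{\cl_-\xi}{ug}\geq0$ for every increasing $g$ with $ug\in L^2$. Then
\begin{equation}\label{ineq}
\ell(\xi)\geq\ell(u)\frac{\dpr{\xi}{u}}{\|u\|^2}.
\end{equation}
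\end{lemma}
\begin{proof}
Let $G$ be increasing with $uG\in L^2$, and put $\overline G=\|u\|^{-2}\int Gu^2$. Since $u(G-\overline G)\perp u$, the equation $\cl_-\eta=u(G-\overline G)$ has an even solution. By Proposition \ref{sturm}(3), $\eta/u$ is increasing. Hence $\dpr{\xi}{u(G-\overline G)}=\dpr{\cl_-\xi}{\eta}\geq0$, that is,
$$
\int Gu\xi\geq\frac{\dpr{\xi}{u}}{\|u\|^2}\int Gu^2 .
$$
Now take
$$
G=2\om+U+3\delta^{-3}\sum_{j:\,L_j<\infty}L_j1_{\{|x_j|>L_j-\delta\}} .
$$
The functions $u,\xi\in\cd$ vanish on $\p\Om$. So the two integrals converge to $\ell(\xi)$ and $\ell(u)$ as $\delta\downarrow0$.
\end{proof}

\begin{proposition}\label{nondeg}
If $u$ is a wave with $\mu_1(\cl_+)\geq0$, then $\mu_1(\cl_+)>0$.
\end{proposition}
\begin{proof}
Suppose that $\mu_1(\cl_+)=0$. Let $\Psi_1=\Psi_0h$ be the kernel element given by Proposition \ref{sturm}(2). It belongs to $\cd$. From $\cl_+u=-qu^p$ we get
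\begin{equation}\label{orth}
\int u^p\Psi_0h=0 .
\end{equation}
By \eqref{ulog} and Proposition \ref{sturm}(1), both $u\Psi_0$ and $u^p\Psi_0$ are admissible weights in Lemma \ref{fkg}.

Part (2) of that lemma, with $m=u\Psi_0$ and $k=u^q$, together with \eqref{orth}, gives $\dpr{\Psi_1}{u}>0$. Next, $\cl_-\Psi_1=qu^q\Psi_1$. Part (1), with $m=u^p\Psi_0$, together with \eqref{orth}, gives
$$
\dpr{\cl_-\Psi_1}{ug}=q\int u^p\Psi_0hg\geq0
$$
for every increasing $g$ with $ug\in L^2$. Lemma \ref{dual} and \eqref{poh} now imply $\ell(\Psi_1)>0$. But $\ell(\Psi_1)=0$ by \eqref{ell}, a contradiction.
\end{proof}

\begin{proposition}\label{branch}
Let $u$ be a wave of frequency $\om_0$ with $\mu_1(\cl_+)\geq0$. Then there is a $C^1$ curve of waves $[\om_0,\infty)\ni\om\mapsto u_\om\in X$, with $u_{\om_0}=u$, along which $\mu_1(\cl_+)>0$.
\end{proposition}
\begin{proof}
By Proposition \ref{nondeg}, $\cl_+$ is invertible on even functions. The implicit function theorem, applied to $(\ch+\om)u=\max(u,0)^p$ in the even subspace of $X$, gives a locally unique curve of non-zero solutions. They are positive by the maximum principle, so they are waves. The condition $\mu_1(\cl_+)>0$ is open.

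Let $[\om_0,\om_1)$ be the maximal interval of such a curve, and suppose $\om_1<\infty$. From $\cl_+\p_\om u_\om=-u_\om$ and $\cl_+u_\om=-qu_\om^p$ we obtain
$$
0<\frac{d}{d\om}\int u_\om^{p+1}=\frac{p+1}{q}\|u_\om\|^2\leq\frac{p+1}{q(\om+\si_0)}\int u_\om^{p+1}.
$$
So $\int u_\om^{p+1}=\dpr{(\ch+\om)u_\om}{u_\om}$ stays between two positive constants. By Lemma \ref{compact} and the equation, $u_\om$ converges in $X$ along a sequence $\om\uparrow\om_1$. The limit is a wave with $\mu_1(\cl_+)\geq0$. By Proposition \ref{nondeg} and local uniqueness, the curve continues past $\om_1$, a contradiction.
\end{proof}

\subsection{Comparison of two waves}
Let $a,b$ be waves with frequencies $\om_a\geq\om_b$. Nothing is assumed about their Morse indices. Define
$$
W(a,b)=p\int_0^1(sa+(1-s)b)^q\,ds,\qquad A=\ch+\om_a-W(a,b),
$$
so that $W(a,b)(a-b)=a^p-b^p$. By Proposition \ref{super}, $W(a,b)$ is supermodular. Since $q\geq1$, the bounded function
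$$
\kappa:=W(a,b)-b^q=qa\int_0^1(sa+(1-s)b)^{q-1}\,ds
$$
is positive and strictly decreasing. The equations for $a$ and $b$ yield
\begin{equation}\label{two}
Aa=-\kappa b,\qquad A(b-a)=(\om_a-\om_b)\,b .
\end{equation}
The first identity shows that $\mu_0(A)<0$. When $\om_a>\om_b$, the functions $b$ and $\kappa b$ take over the roles that $u$ and $u^p$ have in \cite{SS}.

\begin{proposition}\label{secant}
If $\om_a>\om_b$, then $\mu_1(A)\neq0$. If in addition $\mu_1(A)>0$, then $b-a\in\cc_A$.
\end{proposition}
\begin{proof}
Suppose that $\mu_1(A)=0$, and take $\Psi_1=\Psi_0h$ from Proposition \ref{sturm}(2). By \eqref{two}, $\Psi_1$ is orthogonal to both $b$ and $\kappa b$. With $m=b\Psi_0$, this reads
$$
\int mh=\int m\kappa h=0 .
$$
Since $m\preceq m$, this contradicts Lemma \ref{fkg}(2).

Next, $b$ is the first eigenfunction of $\ch+\om_b-b^q$, and $W(a,b)-b^q$ is decreasing. So $b\in\cc_A$ by Proposition \ref{sturm}(1). If $\mu_1(A)>0$, then \eqref{two} and Proposition \ref{sturm}(3) give $b-a\in\cc_A$.
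\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $u_*$ be any wave, of frequency $\om_*$. Choose $\om_0\in(-\si_0,\om_*)$ close to $-\si_0$. Let $u_\om$, $\om\geq\om_0$, be the curve of Proposition \ref{branch} that starts at the wave $v_{\om_0}$ of Proposition \ref{exist}. We will show that $u_*=u_{\om_*}$. Consider
$$
A(\om)=\ch+\max(\om,\om_*)-W(u_\om,u_*),\qquad\om\geq\om_0 .
$$
The function $\om\mapsto\mu_1(A(\om))$ is continuous. By Proposition \ref{secant}, it can vanish only at $\om_*$. We determine its sign at the two ends.

As $\om_0\downarrow-\si_0$, we have $v_{\om_0}\to0$ in $L^{p+1}$, so $W(v_{\om_0},u_*)\to u_*^q$ in $L^{(p+1)/q}$. Since $\mu_1(\ch+\om_*-u_*^q)>0$, we get $\mu_1(A(\om_0))>0$ for all $\om_0$ sufficiently close to $-\si_0$.

By convexity, $W(u_\om,u_*)\leq\frac p2(u_\om^q+u_*^q)$. So for $\om>\om_*$,
$$
A(\om)\geq\frac12(\ch+\om-pu_\om^q)+\frac12(\ch+\om-pu_*^q).
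$$
The first operator on the right has $\mu_1>0$ by Proposition \ref{branch}. The second is non-negative for large $\om$, because $u_*$ is bounded. Thus $\mu_1(A(\om))>0$ for large $\om$.

It follows that $\mu_1(A(\om))>0$ for every $\om\neq\om_*$. Let $\Psi_{0,\om}$ be the first eigenfunction of $A(\om)$. By Proposition \ref{secant},
$$
\frac{u_\om-u_*}{\Psi_{0,\om}}\quad\text{is increasing for }\om<\om_*\text{ and decreasing for }\om>\om_* .
$$
Both $u_\om$ and $\Psi_{0,\om}$ are continuous in $\om$ with values in $L^2$. Letting $\om\to\om_*$ from either side, we see that the quotient at $\om_*$ is both increasing and decreasing. Hence $u_{\om_*}-u_*=c\Psi_{0,\om_*}$ for a constant $c$. By \eqref{two}, $A(\om_*)(u_{\om_*}-u_*)=0$, whereas $\mu_0(A(\om_*))<0$. Therefore $c=0$ and $u_*=u_{\om_*}$.

Given two waves of frequency $\om_*$, we can choose one $\om_0$ that works for both. So they coincide. Together with Propositions \ref{apost} and \ref{exist}, this proves existence and uniqueness. The $C^1$ dependence on $\om$, and the inequalities $\mu_0(\cl_+)<0<\mu_1(\cl_+)$, follow from Proposition \ref{branch}.

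Finally, $\cl_+$ commutes with the coordinate reflections. Each of their joint eigenspaces, other than the even one, consists of functions that are odd in some $x_i$. Lemma \ref{odd} therefore completes the description of the negative spectrum and of the kernel. \qed

\subsection{Proof of Theorem \ref{mass}}
Let $u=u_\om$ and $\xi=-\p_\om u_\om$. Then $\cl_+\xi=u$ and $\xi\in\cd$. We have to show that $\dpr{\xi}{u}<0$.

Let $\Psi_0$ be the first eigenfunction of $\cl_+$. By \eqref{ulog} and Proposition \ref{sturm}(3), $\xi=\Psi_0h$ with $h$ increasing. Moreover,
$$
q\int u^p\Psi_0h=-\|u\|^2,\qquad\cl_-\xi=qu^q\xi+u .
$$
For increasing $g$ with $ug\in L^2$, Lemma \ref{fkg}(1) with $m=u^p\Psi_0$ gives
$$
\dpr{\cl_-\xi}{ug}\geq\int u^2(1-k)g,\qquad k:=\frac{\|u\|^2}{\int u^p\Psi_0}\;u^q\,\frac{\Psi_0}{u}.
$$
Here $\int u^2(1-k)=0$. By \eqref{ulog}, $k$ is bounded and strictly decreasing.

Take $\zeta\in C_c^\infty(\Om_+)$, extended evenly. Then $\cl_-(u\zeta)=u\chi$, where
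$$
\chi=-\Delta\zeta-2\nabla\log u\cdot\nabla\zeta\in C^1_c(\Om_+),\qquad\int u^2\chi=0 .
$$
For small $|\epsilon|$, the function $1-k+\epsilon\chi$ is increasing. Lemma \ref{fkg}(1) with $m=u^2$ then shows that
$$
\dpr{\cl_-(\xi+\epsilon u\zeta)}{ug}\geq\int u^2(1-k+\epsilon\chi)g\geq0 .
$$
By Lemma \ref{dual}, \eqref{ineq} holds for $\xi+\epsilon u\zeta$, for all small $\epsilon$ of either sign.

We claim that \eqref{ineq} is strict for $\xi$. Otherwise, equality holds for every $u\zeta$, which means that $2\om+U\equiv\ell(u)/\|u\|^2$ in $\Om$. As $U(0)=0$, this forces $V\equiv0$ in $\Om$ and $\ell(u)=2\om\|u\|^2$. The boundary integral in $\ell(u)$ then vanishes, so $\Om=\R^n$ by Hopf's lemma. This case was excluded.

Using \eqref{ell} and $q\leq\frac4n$, we conclude that
$$
\ell(u)\frac{\dpr{\xi}{u}}{\|u\|^2}<\ell(\xi)=-\dpr{R}{u}=-\Big(\frac2q-\frac n2\Big)\|u\|^2\leq0 .
$$
By \eqref{poh}, $\frac{d}{d\om}\|u_\om\|^2=-2\dpr{\xi}{u}>0$.

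Now let $f$ be a normalized ground state of mass $M$. Then $v=|f|$ is one as well. It solves \eqref{eq} for some $\om\in\R$, and since $v>0$, the phase of $f$ is constant. The nonlinear term in $E$ is negative, so $E[v]\leq\frac12\si_0M$. Consequently,
$$
-\om M=2E[v]-\frac q{p+1}\int v^{p+1}<\si_0M .
$$
Thus $\om>-\si_0$, and $v$ is a translate of $u_\om$ by Theorem \ref{main}. By the strict monotonicity just proved, $M$ determines $\om$. \qed

\appendix
\section{Smoothness, decay and symmetry: Proof of Proposition \ref{apost}}
Extended by zero, $u$ is an $H^1(\R^n)$ subsolution of $-\Delta u\leq(|\om|+u^q)u$. Here $u^q\in L^{(p+1)/q}$ and $\frac{p+1}q>\frac n2$. The De Giorgi--Moser estimate gives
$$
\sup_{B_1(y)}u\leq C\|u\|_{L^2(B_2(y))}.
$$
So $u$ is bounded and tends to zero at infinity.

Suppose that $\xi\in X$ solves $(\ch+\om)\xi=F\xi+cu$, where $F$ is bounded and tends to zero at infinity. Put $\vartheta=\min(\delta|x|,N)$. Testing with $e^{2\vartheta}\xi$ gives
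$$
(\om+\si_0-\delta^2)\|e^\vartheta\xi\|^2\leq\int Fe^{2\vartheta}\xi^2+|c|\,\|e^\vartheta u\|\,\|e^\vartheta\xi\| .
$$
Take $\delta$ small and let $N\to\infty$. We get $e^{\delta|x|}\xi\in L^2$, first for $\xi=u$ (with $F=u^q$, $c=0$), and then in general. The local supremum estimate gives pointwise exponential decay. Since $V$ grows polynomially, $\Delta\xi$ decays exponentially too.

After odd reflection across the faces, interior $W^{2,r}$ estimates apply on unit balls for all $r<\infty$. They give the assertion about $\cd$. Applied also to the differentiated equation for $u$, they give the stated bounds on $\p^\alpha u$.

For the symmetry we use moving planes \cite{GNN}, in integral form. Fix $j$. Let $\tau\in(0,L_j)$, or $\tau\in\R$ if $j$ is free. Let $u^\tau$ be the reflection of $u$ in the plane $x_j=\tau$, and put $z_\tau=\max(u-u^\tau,0)1_{\{x_j>\tau\}}\in X$. In the cap $x_j>\tau$ we have $V^\tau\leq V$. Therefore
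$$
c\|z_\tau\|^2_{L^{p+1}}\leq\dpr{(\ch+\om)z_\tau}{z_\tau}\leq p\|u\|^q_{L^{p+1}(\{z_\tau>0\})}\|z_\tau\|^2_{L^{p+1}} .
$$
Thus $z_\tau=0$ whenever $\int_{\{z_\tau>0\}}u^{p+1}$ is below a fixed constant. This is the case for $\tau$ near $L_j$.

If $z_\tau=0$, the strong maximum principle leaves two options in the cap. The first is $u<u^\tau$. Then $\p_ju<0$ on the plane by Hopf's lemma, and by dominated convergence the plane can be moved further. The second is $u\equiv u^\tau$.

For $\tau>0$, the second option is impossible if $L_j<\infty$, because $u$ vanishes on the face $x_j=L_j$. It is also impossible if $L_j=\infty$ and $V_j\not\equiv0$, because it would give $V_j(s)=V_j(s-2\tau)$ for large $s$, whereas $V_j\to\infty$. So in a direction that is not free, the plane reaches $\tau=0$ from both sides. In a free direction, the decay of $u$ forces the plane to stop at a plane of symmetry, which we translate to $x_j=0$. \qed

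\end{document}
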